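# Canonical countable bases and the classification of manifolds and polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We assign to every locally polyhedral space, in a Borel way, a countable lattice of open sets whose isomorphism type is a complete homeomorphism invariant. This determines the Borel complexity of homeomorphism for topological manifolds of every dimension and for locally finite simplicial complexes. The method also applies to Hilbert cube manifolds and to smooth manifolds. We further show that manifolds form a Borel class of locally compact spaces, and that for n ≥ 5 the full complexity occurs already among contractible open subsets of ℝⁿ.

## 1. Introduction

All spaces are second countable and Hausdorff. An equivalence relation is *classifiable by countable structures* if it is Borel reducible to isomorphism of countable structures. It is *Borel complete* if it is Borel bireducible with isomorphism of countable graphs.

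### Previous results

There are only countably many compact manifolds up to homeomorphism (Cheeger–Kister [CK]). For noncompact spaces the best results are the following.

- Bergfalk and Smythe [BeS] proved that homeomorphism of surfaces is Borel complete.
- Iannella and Weinstein [IW] proved this in dimensions 2 and 3. They also classified by countable structures simplicial complexes up to **PL** homeomorphism, open subsets of ℝ² and ℝ³, and Cantor sets in ℝ³.
- Graph isomorphism reduces to homeomorphism of n-manifolds for every n ≥ 2. The upper bound for n ≥ 4 is left open in [IW].
- As reported in [IW], Gompf and Panagiotopoulos have announced an approach to that upper bound for topological and smooth n-manifolds. I know of no written proof. As reported in [BeS], they have also shown that contractible 3-manifolds and exotic ℝ⁴'s are not classifiable by real numbers.

The proofs in [BeS, IW] use triangulations. In higher dimensions triangulations need not exist, and homeomorphic complexes need not be PL homeomorphic [Mi]. Some local hypothesis is necessary: neither absolute retracts in ℝ³ [DV] nor complex surfaces up to biholomorphism [HK] are classifiable by countable structures.

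### New results

A space is *locally polyhedral* if each point has a neighbourhood homeomorphic to an open subset of a finite simplicial complex. This includes all locally finite complexes and all topological manifolds, with or without boundary. Let Q be the Hilbert cube.

**Theorem A.** One can assign, in a Borel way, to each locally polyhedral space M a countable basis B(M) of relatively compact open sets, closed under ∪ and ∩, such that:

1. every lattice isomorphism B(M) → B(N) is induced by a homeomorphism M → N;
2. every homeomorphism M → N can be approximated, in the fine topology, by homeomorphisms carrying B(M) onto B(N).

In particular, M and N are homeomorphic if and only if B(M) ≅ B(N). The same holds for Q-manifolds. Smooth n-manifolds are classified up to diffeomorphism by a countable expansion of such a lattice.

In the topological cases the space need not be given with an atlas.

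**Theorem B.** In the standard Borel space of locally compact Polish spaces, the topological n-manifolds, the locally polyhedral spaces and the Q-manifolds each form a Borel set. On each of these sets an atlas can be chosen in a Borel way.

**Corollary C.** The following relations are Borel complete:

- homeomorphism of topological n-manifolds, for each n ≥ 2;
- diffeomorphism of smooth n-manifolds, for each n ≥ 2;
- homeomorphism of countable locally finite simplicial complexes;
- homeomorphism of Q-manifolds.

For every n ≥ 2, open subsets of ℝⁿ up to homeomorphism and Cantor sets in ℝⁿ up to ambient homeomorphism are classifiable by countable structures.

**Theorem D.** For n ≥ 5, homeomorphism of contractible open subsets of ℝⁿ is Borel complete. Hence so is homeomorphism of contractible open n-manifolds.

The first two items of Corollary C are the goal of the announcement mentioned above. The results on polyhedra and Q-manifolds, and Theorems B and D, go beyond what is reported of it.

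### Method

The key idea comes from Bice and Starling [BS]. A locally compact space is encoded by a *first-order* structure, namely any lattice basis of relatively compact open sets. Unlike the lattice of all open sets, such a basis can be countable. The difficulty is to choose one whose isomorphism type depends only on the space. Iannella and Weinstein use a related duality and choose rational polyhedra.

We instead make a Löwenheim–Skolem construction inside the pseudogroup of all local homeomorphisms. It yields a countable family Γ such that every manifold has a Γ-atlas, unique up to isomorphism. The sets with a finite description in this atlas form the basis.

The combination of separability with deformation of embeddings goes back to [CK]. The chart-by-chart inductions follow the usual pattern of smoothing theory, as in Sullivan's construction of Lipschitz structures [Su].

## 2. Flexible pseudogroups

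Let (X,d) be a locally compact separable metric space. A *pseudogroup* 𝒢 on X is a set of homeomorphisms between open subsets of X. It contains the identity, is closed under composition, inversion and restriction, and contains every such homeomorphism that is locally in 𝒢.

A *𝒢-manifold* is a space with an atlas of charts onto open subsets of X whose transition maps lie in 𝒢. A *𝒢-isomorphism* is a homeomorphism whose coordinate expressions lie in 𝒢.

Let E(U) be the set of members of 𝒢 with domain U. Let H be the group of members of 𝒢 that map all of X onto X.

**Definition.** 𝒢 is *flexible* if it satisfies the following two conditions.

**(P)** H has a Polish group topology for which its action on X is continuous.

**(F)** For each relatively compact open U, the set E(U) has a second countable topology with the following property. Let f ∈ E(U), let C ⊂ U be compact, let D be closed in U, let W be an open neighbourhood of D in U, and let ε > 0. Then for each g ∈ E(U) sufficiently near f with g|W = f|W, there is f′ ∈ E(U) such that

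- f′(U) = f(U) and d(f′,f) < ε everywhere;
- f′ = g on C;
- f′ = f on D and outside a compact subset of U.

We use the deformation theorem for open embeddings. It is due to Edwards and Kirby [EK] for manifolds, Siebenmann [Si] for polyhedra, and Fathi and Visetti [FV] for Q-manifolds. Spaces of embeddings carry the compact-open topology.

**Deformation theorem.** Let Y be homeomorphic to an open subset of a finite simplicial complex or of Q. Let C ⊂ Y be compact, D ⊂ Y closed, D′ a closed neighbourhood of D, and U′ an open set containing C ∪ D′. Let ι: U′ → Y be the inclusion.

There is a compact K ⊂ U′ with the following property. Every open embedding g: U′ → Y that is sufficiently near ι and equals ι on D′ has an isotopy g_t through open embeddings with g₀ = g, g₁ = ι on C ∪ D, and g_t = g outside K. Moreover g₁ → ι as g → ι.

**Lemma 1.** The following pseudogroups are flexible.

(a) All homeomorphisms between open subsets of X, where X is ℝⁿ, or Q, or the disjoint union of all finite complexes with vertices in ℕ.

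(b) All diffeomorphisms between open subsets of ℝⁿ.

*Proof.* Condition (P) is standard. For (F), use the compact-open topology in (a) and the weak C¹ topology in (b). Precomposing with f⁻¹ and replacing U by f(U), we may assume that f is the inclusion.

(b) Choose a smooth function χ, compactly supported in U and equal to 1 on C. Put f′ = id + χ·(g − id). For g near the inclusion, f′ is uniformly C¹-close to the identity. It is therefore a diffeomorphism of ℝⁿ supported in U, and it has the required properties.

(a) Choose an open U₀ ⊃ C with compact closure in U, and a closed neighbourhood D′ ⊂ W of D in U. Put U′ = U₀ ∪ W. If g is near the inclusion and fixes W pointwise, then g(U′) ⊂ U. Apply the deformation theorem to g|U′ with Y = U.

We claim that g_t(U′) does not depend on t. Fix y ∉ g(U′∖K). The set

T = {t : y ∈ g_t(U′)} = {t : y ∈ g_t(K)}

is closed. To see that it is open, let y = g_s(x). Choose a compact neighbourhood N of x in U′ and a connected open O ∋ y with closure in g_s(int N). For t near s, the set g_t(∂N) misses O and g_t(x) ∈ O. Thus O ∩ g_t(N) = O ∩ g_t(int N) is nonempty and clopen in O, so it contains y. This proves the claim.

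Define f′ to be g∘g₁⁻¹ on g(U′), and the identity on U∖g₁(K). These two open sets cover U, and the definitions agree on their intersection. So f′ is a compactly supported homeomorphism of U, and it equals g on C ∪ D. It moves points by at most max_{x∈K} d(g(x),g₁(x)), which tends to 0 as g tends to the inclusion. ∎

For the third space in (a), the 𝒢-manifolds are exactly the locally polyhedral spaces.

## 3. Existence and uniqueness of Γ-atlases

Fix a flexible 𝒢. Fix a countable basis 𝒱 of X consisting of relatively compact open sets, containing ∅ and closed under finite unions and intersections.

For Δ ⊂ 𝒢, call a map p: W → X *finitely Δ* if W is a finite union of members of 𝒱, on each of which p is the restriction of a member of Δ. If Δ is countable, there are only countably many such maps.

**Lemma 2.** There is a countable Γ ⊂ 𝒢, containing id_X and closed under composition and inversion, with the following property. Whenever U ∈ 𝒱 and p is finitely Γ with domain W ⊂ U, the set Γ contains a dense subset of {g ∈ E(U) : g|W = p}.

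*Proof.* Let Γ₀ = {id_X}. Form Γ_{m+1} by adding to Γ_m all composites and inverses of its members, together with a countable dense subset of {g ∈ E(U) : g|W = p} for each U ∈ 𝒱 and each finitely Γ_m map p with domain W ⊂ U. Put Γ = ⋃Γ_m. Every finitely Γ map is finitely Γ_m for some m. ∎

Fix this Γ. A member of 𝒢 is *Γ at x* if it agrees near x with a member of Γ. This is an open condition on x. It is *Γ on A* if it is Γ at every point of A.

A *Γ-atlas* is an atlas whose transition maps are Γ everywhere, and a *Γ-manifold* is a space with a Γ-atlas. For a 𝒢-isomorphism between Γ-manifolds, being Γ at a point is defined in charts and does not depend on the charts chosen. A *Γ-isomorphism* is one that is Γ everywhere. The space X is a Γ-manifold, and so is each open subset of a Γ-manifold.

**Lemma 3.** Let f: Ω → Ω′ be in 𝒢 and be Γ on a relatively closed set D ⊂ Ω. Let C ⊂ Ω be compact and ε > 0. There is f′ ∈ 𝒢 from Ω onto Ω′ that is Γ on C ∪ D, is ε-close to f, and equals f outside a compact subset of Ω.

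*Proof.* Choose U ∈ 𝒱 with C ⊂ U and cl U ⊂ Ω. Cover the compact set D ∩ cl U by finitely many members of 𝒱 on each of which f agrees with a member of Γ. Let W be the intersection of their union with U. Then f|W is finitely Γ.

Choose a compact neighbourhood C′ of C in U, and a relatively closed neighbourhood D′ ⊂ W of D ∩ U in U. By Lemma 2 there are g ∈ Γ ∩ E(U) arbitrarily near f|U with g|W = f|W. Apply (F) to such a g with C′ and D′, and extend the resulting map by f outside U.

The new map agrees with g near C. It agrees with f near D ∩ U by the choice of D′. It agrees with f near D∖U because the change is confined to a compact subset of U. ∎

**Proposition 4 (uniqueness).** Let f: M → N be a 𝒢-isomorphism between Γ-manifolds, and let A ⊂ M be closed. Let ρ be a compatible metric on N and ε: M → (0,∞) a continuous function. There is a 𝒢-isomorphism f′: M → N that is Γ on A and satisfies ρ(f′(x),f(x)) < ε(x) for all x. If A is compact, we can take f′ = f outside a compact set.

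*Proof.* Enlarge ρ so that its closed balls are compact, and assume ε ≤ 1.

Choose a locally finite family (P_j)_{j≥1} of relatively compact open sets, and compact sets C_j ⊂ P_j covering A. Arrange that P_j lies in a chart domain of M and that f(cl P_j) lies in a chart domain N_j of N. Take the family finite if A is compact. By local finiteness we may decrease ε so that

ε(x) < dist(f(cl P_j), N∖N_j) for all x ∈ cl P_j.

Starting from f₀ = f, we construct 𝒢-isomorphisms f_j: M → N such that

- f_j is Γ on C₁ ∪ … ∪ C_j;
- f_j = f_{j−1} outside a compact subset of P_j;
- ρ(f_j(x), f_{j−1}(x)) ≤ 2^{−j−1}ε(x) for all x.

Given f_{j−1}, the estimates show that f_{j−1}(cl P_j) is a compact subset of N_j. Apply Lemma 3, in coordinates, to f_{j−1}: P_j → f_{j−1}(P_j), with C = C_j and D = P_j ∩ ⋃_{i<j}C_i. The inverse of the chart of N_j is uniformly continuous on compact sets, so the required estimate can be met. This defines f_j.

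The sequence (f_j) is eventually constant on each compact set. Its limit f′ is therefore injective, locally a 𝒢-isomorphism, Γ on A, and within ε/2 of f.

Finally, let y ∈ N. All the points f_j⁻¹(y) lie in the compact set {x : ρ(f(x),y) ≤ 1}, on which f_j = f′ for large j. Hence y is in the range of f′. ∎

Now let M be a 𝒢-manifold with charts φ_k: M_k → X, for k ∈ ℕ. Let C_k ⊂ M_k be compact sets whose interiors cover M.

Call a finite or infinite sequence (h_i) in H *good* if, with ψ_i = h_iφ_i, each transition ψ_iψ_j⁻¹ is Γ on ψ_j(C_i ∩ C_j). An infinite good sequence gives a Γ-atlas (ψ_i | int C_i) compatible with the given 𝒢-structure.

**Proposition 5 (existence).** Every good sequence (h₀,…,h_{k−1}) has a good extension (h₀,…,h_k).

*Proof.* For i,j < k, the points of M_i ∩ M_j at which the transition between ψ_i and ψ_j is Γ form an open set O_{ij} ⊃ C_i ∩ C_j. The compact sets C_i∖O_{ij} and C_j∖O_{ij} are disjoint. Separating them, we find open sets O_i with C_i ⊂ O_i ⊂ M_i and O_i ∩ O_j ⊂ O_{ij}. The charts ψ_i|O_i make O = ⋃_{i<k}O_i a Γ-manifold.

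Apply Proposition 4 to φ_k: O ∩ M_k → φ_k(O ∩ M_k) and the compact set A = C_k ∩ ⋃_{i<k}C_i. This gives a map f′ that is Γ on A and equals φ_k outside a compact set. Then f′φ_k⁻¹ is a compactly supported automorphism of φ_k(O ∩ M_k). Its extension by the identity is the required h_k ∈ H. ∎

## 4. The invariant

We use the duality of Bice and Starling in the following form.

**Lemma 6** ([BS, Propositions 1.2, 1.3 and 3.2]). Let B and B′ be bases of relatively compact open sets in locally compact spaces M and M′. Suppose both contain ∅ and are closed under ∪ and ∩. Then every lattice isomorphism B → B′ has the form b ↦ f(b) for a homeomorphism f: M → M′.

*Proof.* Write a ⋐ b if cl a ⊂ b. This relation is definable in the lattice:

a ⋐ b ⇔ ∀c ∃w (w ∩ a = ∅ and c ⊂ w ∪ b).

For ⇒, cover the compact set (cl c)∖b by finitely many basic sets missing a. For ⇐, take c ⊃ cl a.

By compactness, the members of a proper ⋐-filter have a common point. It follows that the maximal proper ⋐-filters are exactly the sets B_x = {b : x ∈ b}. A lattice isomorphism θ therefore determines a bijection f with θ(B_x) = B′_{f(x)}. Then f(b) = θ(b) for all b, so f is a homeomorphism. ∎

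Let M have a countable Γ-atlas (ψ_i). A *cell* is a map c: V → M, with V ∈ 𝒱, that extends to a Γ-isomorphism from an open neighbourhood of cl V onto an open subset of M.

A *cell code* is a finite list (V; (V_a,γ_a,i_a)_{a<r}) with V,V_a ∈ 𝒱, γ_a ∈ Γ, i_a ∈ ℕ and cl V ⊂ ⋃V_a. It is *valid* if each map ψ_{i_a}⁻¹γ_a is defined on V_a, and these restrictions glue to an injective map on ⋃V_a. A valid code defines a cell by restriction to V. By compactness of cl V, every cell has a valid code. Hence **there are only countably many cells**.

Let **B(M)** be the lattice generated under ∪ and ∩ by the ranges of cells. It is a countable basis of relatively compact open sets.

Let **S(M)** be the countable structure with two sorts, the lattice B(M) and the set of cells, and with one relation for each V ∈ 𝒱:

R_V(c,b) ⇔ V ⊂ dom c and c(V) = b.

**Proposition 7.** Two Γ-manifolds M and N are 𝒢-isomorphic if and only if S(M) ≅ S(N). If 𝒢 consists of all homeomorphisms between open subsets of X, then assertions 1 and 2 of Theorem A hold.

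*Proof.* By Proposition 4 with A = M, every 𝒢-isomorphism can be finely approximated by Γ-isomorphisms. A Γ-isomorphism f gives a bijection c ↦ f∘c between cells. It therefore carries B(M) onto B(N) and induces S(M) ≅ S(N). With Lemma 6, this proves assertions 1 and 2.

Conversely, let θ: S(M) → S(N) be an isomorphism. Let f be the homeomorphism inducing θ on the lattices. For a cell c we have c(V) ∈ B(M) whenever V ∈ 𝒱 and V ⊂ dom c. The relations R_V thus show that c and θ(c) have the same domain, and that θ(c)(V) = f(c(V)) for all such V. Hence θ(c) = f∘c. The ranges of cells cover M, so f is a Γ-isomorphism. ∎

## 5. The construction is Borel

A *Borel family of atlases* consists of a standard Borel space Z and, for each z ∈ Z, a 𝒢-manifold M^z with an atlas (φ_i^z)_{i∈ℕ}, such that each set

{(z,x,y) : φ_i^z(φ_j^z)⁻¹(x) = y}

is Borel. Empty charts are allowed. This covers the usual parametrizations of manifolds by charts and transition maps. We often omit the superscript z.

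We use the Arsenin–Kunugui theorem [Ke, 18.18]:

**(★)** If Y is Polish and a Borel subset of Z × Y has σ-compact sections, then its projection to Z is Borel.

Graphs of members of 𝒢 are locally closed, and Boolean combinations of open subsets of X^m are σ-compact. So (★) shows that composites, inverses, domains and ranges of Borel families of members of 𝒢 are again Borel families. It also shows that inclusion between two Borel families of such Boolean combinations is a Borel condition.

In particular, for Borel families of maps f_z ∈ 𝒢 and compact sets C_z, the following conditions are Borel:

- f_z is defined on V and agrees there with γ;
- f_z is Γ at x;
- f_z is Γ on C_z.

The second is a countable union of conditions of the first kind. The third follows from the second by (★), since the set of points of C_z where it fails is compact.

**Proposition 8.** For a Borel family of atlases, one can choose a Borel family of compatible Γ-atlases. The resulting maps z ↦ B(M^z) and z ↦ S(M^z) are Borel.

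*Proof.* Reindex the charts by pairs (i,V) with V ∈ 𝒱, repeating φ_i. To (i,V) attach the compact set φ_i⁻¹(cl V) if cl V ⊂ ran φ_i, and ∅ otherwise. This gives charts φ_k and compact sets C_k as in Section 3.

Suppose Borel functions h₀,…,h_{k−1}: Z → H have been chosen and form a good sequence for each z. The condition that h ∈ H gives a good extension is Borel in (z,h). It depends only on the restriction of h to an arbitrarily small neighbourhood of the compact set

A_z = φ_k(C_k ∩ ⋃_{i<k}C_i).

For V ∈ 𝒱, choose a Borel transversal T_V ⊂ H for the left cosets of the closed subgroup fixing V pointwise [Ke, 12.17]. For each finite list λ = (V_a,γ_a,i_a)_{a<r} with V_a ∈ 𝒱, γ_a ∈ Γ and i_a < k, put V = ⋃V_a. Let D_λ be the set of (z,h) ∈ Z × T_V such that

- h gives a good extension, and
- for every a, the map γ_aψ_{i_a}φ_k⁻¹ is defined on V_a and equals h there.

The set D_λ is Borel. The second condition determines h|V, so each section has at most one point. By the Lusin–Souslin theorem [Ke, 15.1], D_λ is the graph of a Borel function with Borel domain.

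These countably many domains cover Z. Indeed, Proposition 5 gives a good extension h. Near each point of A_z it has the form γψ_iφ_k⁻¹ with γ ∈ Γ and i < k. Compactness gives a list λ with A_z ⊂ V satisfying the second condition. The representative of h in T_V then satisfies both conditions.

Define h_k(z) using the first λ whose domain contains z. By induction we obtain a Borel family of Γ-atlases.

Validity of a cell code is now Borel in z. It says that each ψ_{i_a}⁻¹γ_a is defined on V_a, and that for all a,b the graph of γ_b⁻¹ψ_{i_b}ψ_{i_a}⁻¹γ_a meets V_a × V_b exactly in the diagonal. Equality of coded cells, inclusion between lattice expressions in their ranges, and the relations R_V can all be checked in the countably many charts. They are therefore Borel by (★).

Choose the first code for each element. This presents B(M^z) and S(M^z) on subsets of ℕ in a Borel way. To make the universe equal to ℕ, add infinitely many marked dummy elements. ∎

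Lemma 1 and Propositions 7 and 8 prove Theorem A for spaces given with atlases. Theorem B extends it to spaces given without them.

## 6. Proof of Theorem B

Let 𝒢 be one of the pseudogroups in Lemma 1(a). Let ℒ be the space of pairs z = (K,L) of compact subsets of Q with L ⊂ K. The pair z codes the space M^z = K∖L, and every locally compact Polish space has such a code. Let ℒ_X be the set of codes of 𝒢-manifolds.

**Coding charts.** For V ∈ 𝒱, let V⁺ = V ∪ {∞} be the one-point compactification. A chart φ from an open subset of M^z onto V extends to a continuous map K → V⁺, with value ∞ off its domain. Let [φ] be the graph of this extension.

Let G_V be the space of compact subsets of Q × V⁺ that are graphs of partial functions on Q which are injective over V. It is a G_δ subset of the hyperspace, hence Polish. An element R ∈ G_V equals [φ] for a chart of M^z onto V exactly when

pr₁R = K, V ⊂ pr₂R, and L × {∞} ⊂ R.

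These conditions are Borel in (z,R) and closed in R.

Let 𝒜 ⊂ ℒ × (⨆_V G_V)^ℕ be the set of pairs (z,a) such that a lists charts whose domains cover M^z. By (★), 𝒜 is Borel and is a Borel family of atlases. Its projection to ℒ is ℒ_X.

**A closed set of charts independent of the atlas.** For z ∈ ℒ_X, let Φ_V(z) be the closure in G_V of the set of all [φ], where φ is a chart onto V that extends to a chart whose range contains cl V. By the closedness just noted, every element of Φ_V(z) codes a chart.

*Claim.* For any Γ-atlas on M^z, the elements [c⁻¹], where c is a cell with domain V, form a dense subset of Φ_V(z).

They belong to Φ_V(z) by the definition of a cell. For density, let φ: U → Ω be a chart onto an open set Ω ⊃ cl V. By Proposition 4 there are Γ-isomorphisms φ_m: U → Ω converging uniformly to φ. Each c_m = φ_m⁻¹|V is a cell. The collapsing map q: X → V⁺ is uniformly continuous, being continuous and constant outside a compact set. So qφ_m → qφ uniformly on U. Extending these maps by ∞ on K∖U, we get [c_m⁻¹] → [φ | φ⁻¹(V)]. This proves the claim.

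**Selection.** Let O ⊂ G_V be open, and apply Proposition 8 to the family 𝒜. For each cell code, the compact set [c⁻¹] depends in a Borel way on (z,a) wherever the code is valid [Ke, 28.8]. By the claim, the set

𝒜_O = {(z,a) ∈ 𝒜 : Φ_V(z) ∩ O ≠ ∅}

is Borel.

Membership in 𝒜_O does not depend on a. So the projections of 𝒜_O and 𝒜∖𝒜_O are disjoint analytic sets with union ℒ_X. By Lusin's separation theorem, {z ∈ ℒ_X : Φ_V(z) ∩ O ≠ ∅} is relatively Borel in ℒ_X.

The Kuratowski–Ryll-Nardzewski theorem [Ke, 12.13] now gives relatively Borel functions on ℒ_X that enumerate a dense subset of each nonempty Φ_V(z). Use the empty chart when Φ_V(z) is empty. Let a(z) list all these charts, for all V.

These charts cover M^z. Each point x lies in the domain of a chart coded in some Φ_V(z), and every sufficiently close element of Φ_V(z) also takes a value other than ∞ at x.

Extend a to a Borel function on all of ℒ [Ke, 12.2]. Then

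ℒ_X = {z : (z,a(z)) ∈ 𝒜}.

So ℒ_X is Borel, and a is a Borel choice of atlas. ∎

## 7. Proof of Corollary C

The upper bounds follow from Theorem A. For a locally finite complex with vertices in ℕ, use as charts the inclusions of the open vertex stars into the closed stars. For an open subset of ℝⁿ, use its inclusion.

Let C ⊂ ℝⁿ be a Cantor set, with n ≥ 2. It separates no connected open subset of Sⁿ, so Sⁿ is the end compactification of Sⁿ∖C. A homeomorphism Sⁿ∖C → Sⁿ∖C′ therefore extends to Sⁿ and carries C onto C′. Composing with a compactly supported homeomorphism of the connected manifold Sⁿ∖C′, we may assume that it fixes ∞. Thus C ↦ Sⁿ∖C reduces ambient equivalence to homeomorphism of manifolds.

The lower bounds are standard and rest on two facts.

**(I)** Homeomorphism of nonempty closed subsets of the Cantor set is Borel complete (Camerlo–Gao [CG]).

**(II)** Every homeomorphism between compact totally disconnected subsets of the plane extends to the plane [Mo, Chapter 13].

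Place the Cantor set in S². For a nonempty closed subset F of it, the spaces (S²∖F) × T^{n−2} and (S²∖F) × Q have end space F. By (II), their homeomorphism types depend only on that of F. Homeomorphic smooth surfaces are diffeomorphic, so the diffeomorphism type of the first space also depends only on the homeomorphism type of F.

Together with (I), this gives the lower bounds for the three kinds of manifolds. For complexes, triangulate S²∖F in a Borel way [BeS, Theorem G]. ∎

## 8. Proof of Theorem D

Theorem A gives the upper bound. For the lower bound we reduce the relation in (I).

**Construction.** Let Δ be the Poincaré homology sphere with an open ball removed. It is acyclic, and its fundamental group SL₂(𝔽₅) has exactly one element of order 2. By Zeeman [Ze], Δ has a bicollared PL embedding in S⁴. Hence for n ≥ 5, the sphere Sⁿ has an open subset PL homeomorphic to

A × ℝ², where A = int Δ × ℝ^{n−5}.

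Let P ⊂ A be a compact 2-dimensional spine of Δ, and fix p ∈ P. Let Σ = [−1,1]² and J = [−1,1] × {0}. Fix a Cantor set in J that misses the endpoints. For closed F ⊂ J put

Y(F) = (P × F) ∪ ({p} × Σ).

For a nonempty closed subset F of the Cantor set, let W(F) = Sⁿ∖Y(F). This is an open subset of Sⁿ∖{(p,0)} ≅ ℝⁿ, and it depends on F in a Borel way.

**Step 1: if F ≅ F′, then W(F) ≅ W(F′).**

Let h be a homeomorphism of ℝ² supported in Σ. Let h_t(y) = t·h(y/t), with h₀ = id, be its Alexander isotopy. Fix a compactly supported continuous u: A → [0,1] equal to 1 on P. The formula

ĥ(x,y) = (x, h_{u(x)}(y))

extends by the identity to a homeomorphism of Sⁿ. It preserves {p} × Σ and acts as id × h on P × ℝ². It is close to the identity if h is.

By (II), a homeomorphism F → F′ extends to int Σ ≅ ℝ². Composing if necessary with the reflection in J, we may assume that the extension preserves orientation. By the Schoenflies theorem, it then agrees near F with a homeomorphism h supported in Σ. Now ĥ carries Y(F) onto Y(F′).

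**Step 2: for every connected open O ⊂ Sⁿ, the set O∖Y(F) is connected, and its inclusion into O induces an isomorphism on π₁.**

It suffices to show that each map of a compact polyhedron of dimension at most 2 into Sⁿ can be approximated by maps missing Y(F). One then applies this to paths, loops and discs.

Since n ≥ 5, general position lets us assume that the image misses {p} × Σ and meets the 3-dimensional polyhedron P × J in a finite set. Let T ⊂ J be the projection of that finite set. As F is nowhere dense in J and misses its endpoints, there are arbitrarily small homeomorphisms h, supported in Σ and preserving J, with h(T) ∩ F = ∅. Composing with ĥ moves the image off Y(F).

**Step 3: W(F) is contractible.**

Write F = ⋂F_j, where the F_j decrease and each F_j is a finite disjoint union of closed intervals in J. Arrange that each of these intervals meets F and that their maximal length tends to 0.

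The polyhedron Y(F_j) is homotopy equivalent to a wedge of copies of P indexed by π₀(F_j), so it is acyclic. By continuity of Čech cohomology and Alexander duality, W(F) is acyclic. By Step 2 it is simply connected. Hence it is contractible.

**Step 4: W(F) determines F.**

For a space T, let m(T) be the discrete set of free homotopy classes of loops in T whose double is null-homotopic. For a manifold W, put

e(W) = lim← m(W∖K),

where K ranges over the compact subsets of W. With the inverse limit topology, e(W) is a homeomorphism invariant of W.

Choose decreasing open regular neighbourhoods N_j of Y(F_j) that form a neighbourhood basis of Y(F). The sets N_j∖Y(F) are cofinal among complements of compact subsets of W(F). By Step 2, inclusions induce bijections

m(N_j∖Y(F)) → m(N_j) ← m(Y(F_j)),

and these are compatible with the bonding maps.

The group π₁(Y(F_j)) is a free product of copies of SL₂(𝔽₅) indexed by π₀(F_j). In a free product, every element of finite order is conjugate into a factor, and nontrivial elements of different factors are not conjugate. Therefore

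m(Y(F_j)) = {∗} ⊔ π₀(F_j),

where ∗ is the class of constant loops. The bonding maps are those induced by the inclusions F_{j+1} ⊂ F_j.

Thus e(W(F)) is homeomorphic to {∗} ⊔ F. The point ∗ is the thread of constant loops, so it is preserved by homeomorphisms of manifolds. Hence W(F) ≅ W(F′) implies F ≅ F′.

Steps 1, 3 and 4 show that F ↦ W(F) is the required reduction. ∎

For contractible open manifolds of dimensions 3 and 4, and for exotic ℝ⁴'s, Theorem A gives the upper bound. We do not determine whether it is attained in those cases.
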